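\documentclass[a4paper,reqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\bz}{\mathbf z}
\newcommand{\bX}{\mathbf X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\se}{\mathsf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\sh}{\mathsf h}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
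\newcommand{\sT}{\mathsf T}
\newcommand{\sX}{\mathsf X}
\newcommand{\one}{\mathbf 1}
\newcommand{\db}{\bar\partial}
\newcommand{\pv}{\operatorname{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Hydrodynamic limit for a stochastic system of signed Coulomb charges at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ Brownian particles in the plane, half of them positive and half negative, which interact through the Coulomb force without cut-off. The known many-particle limits for this system require the interaction strength $\gamma$ to vanish as $N\to\infty$. We keep $\gamma$ and the noise strength $\sigma$ fixed, anywhere in the range $\gamma<\sigma^2$ in which opposite charges do not stick together. We prove that local equilibrium propagates in time, and that the particle density converges to the solution of the heat equation with diffusivity $\frac12(\sigma^2-\frac\gamma2)$. The term $-\frac\gamma2$ is caused by microscopic correlations and is absent from the mean-field equations. The main step is to show that the plasma carries no shear stress. For this we let the particles inside an ellipse slip along its boundary, and we control concentrations of the stress by a Bochner-type identity.
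\end{abstract}

\section{Introduction}

This paper concerns the limit $N\to\infty$ of the system
\begin{equation}\label{SDE}
dX^i_t=\sigma\,dB^i_t+\gamma\sum_{j\ne i}b^ib^jK(X^i_t-X^j_t)\,dt,\qquad K(x)=\frac{x}{|x|^2},\qquad i=1,\dots,N.
\end{equation}
Here $X^i_t\in\mathbb R^2$ is the position of a particle with sign $b^i\in\{\pm1\}$, the $B^i$ are independent planar Brownian motions, and $\sigma,\gamma>0$. Up to a change of time, the only parameter besides $N$ is
\[
a:=\gamma/\sigma^2 .
\]
The rigorous study of \eqref{SDE} was begun by van Meurs, Peletier and Slangen \cite{MPS}. The present state of knowledge is as follows.
\begin{itemize}
\item For fixed $N$, weak solutions exist if $a<\frac12$ \cite{MPS}. An isolated pair of opposite charges separates after a collision if $a<1$, and sticks together if $a\ge1$ \cite{FJ}.
\item If $N\gamma\to\bar\gamma<\frac12\sigma^2$, then the empirical measures of the two species converge along a subsequence to a solution of the mean-field equations \cite{MPS}
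\begin{equation}\label{MF}
\partial_t\rho^\pm\pm\bar\gamma\operatorname{div}\big[\rho^\pm K*(\rho^+-\rho^-)\big]=\tfrac12\sigma^2\Delta\rho^\pm .
\end{equation}
\item For fixed $a$, the equilibrium of \eqref{SDE} is the two-component plasma at inverse temperature $2a$, which is well studied as $N\to\infty$. We know of no such result for the dynamics.
\end{itemize}
The system thus exists for $a$ of order $1$, while its limit is known for $a$ of order $1/N$. We address two questions.
\begin{enumerate}
\item Does \eqref{SDE} have a limit as $N\to\infty$ with $\sigma$ and $\gamma$ fixed?
\item If so, is it the limit which the mean-field equations predict?
\end{enumerate}
For neutral systems that start in local equilibrium, and for every $a<1$, we show that the answer to the first question is yes and the answer to the second is no.

\subsection{Applications}
System \eqref{SDE} models screw dislocations, vortices and planar electrolytes; see \cite{MPS}. In these applications $\sigma$ and $\gamma$ are set by the temperature and the material. They do not change when particles are added, so fixed $a$ is the natural regime. Neighbouring particles then remain strongly correlated however large $N$ is. In dislocation theory such correlations are accounted for by adding gradient terms to the mean-field equations, on the basis of closure assumptions \cite{GCZ}. We derive a term of this kind, with its exact coefficient.

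\subsection{Related literature}
Mean-field limits for singular forces are surveyed in \cite{MPS}. We mention \cite{Ser} for repulsive and \cite{FJ,BJW} for attractive forces, and \cite{GMPS} for signed particles with a regularized force and no noise. In these works the coupling of each pair vanishes as $N\to\infty$. Van Meurs and Tardy \cite{MT} treat all $a>0$ at fixed $N$, for the variant of \eqref{SDE} in which colliding particles are removed.

In equilibrium, the two-component plasma is stable precisely for $a<1$; see \cite{Fro,GP}. Large deviations in this range are proved in \cite{LSZ}, and the formation of dipoles for $a\geq1$ in \cite{BS}. A scaling argument \cite{SP,HH} shows that the pressure is $1-\frac a2$ times that of an ideal gas. Our result shows that this equation of state also governs the evolution.

With $a$ fixed, the limit $N\to\infty$ is a hydrodynamic limit. We use the relative entropy method of Yau \cite{Yau} together with a one-block estimate in the sense of \cite{GPV}. The classical result for interacting Brownian particles is that of Varadhan \cite{Var}, for short-range repulsive forces in one dimension. In higher dimensions one also has to show that the averaged stress is isotropic; compare the virial theorem in \cite{OVY}. For \eqref{SDE} the force has infinite range, the energy is unbounded from below, and particles collide.

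\subsection{Main results}
Let $0<\gamma<\sigma^2$, let half of the signs be positive, and put $D:=1-\frac a2$. The \emph{local Gibbs measure} with profile $\rho$ is the probability density
\begin{equation}\label{Gibbs}
P_\rho(\bz):=\frac1{Z_\rho}\prod_{i=1}^N\rho(z_i)^{D}\prod_{i<j}|z_i-z_j|^{2ab^ib^j}.
\end{equation}
The profiles that we allow are smooth bounded multiples of Gaussians (Section \ref{s:prel}). We write $H(\cdot|\cdot)$ for the relative entropy.
\begin{enumerate}[label=(\roman*)]
\item (Theorem \ref{t:main}) Suppose that the initial law has relative entropy $o(N)$ with respect to $P_{\rho_0}$. Let $\rho_t$ solve
\begin{equation}\label{heat}
\partial_t\rho=\frac12\Big(\sigma^2-\frac\gamma2\Big)\Delta\rho .
\end{equation}
Then at every time $t$ the law of the particles has relative entropy $o(N)$ with respect to $P_{\rho_t}$, and the empirical measure of each species converges in probability to $\frac12\rho_t$.
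\item (Theorem \ref{t:stress}) For any law with relative entropy and Fisher information of order $N$, the mean shear stress is bounded by a constant times the relative entropy, up to $o(N)$.
\end{enumerate}
Result (ii) is a statement about a single time, and it is the core of the paper. Result (i) covers every limit of the regularized dynamics, and in particular the weak solutions constructed in \cite{MPS}.

\subsection{Outline of the proof}
The drift of a linear statistic splits exactly into a pressure term, which is linear in the density, and a shear stress, which is quadratic in the electric field. The pressure term gives \eqref{heat}. We show that the shear stress is negligible in three steps.

First, we rotate the particles inside a microscopic ellipse along the concentric ellipses, and leave all others in place. This move shears the interior and slips along the boundary. Small Fisher information implies that it cannot lower the energy much. The change in energy is the interior stress, up to terms determined by the field on the boundary. Hence in most blocks the stress reduces to the square of the locally averaged field.

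Second, this averaged field is controlled by the relative entropy, through Gaussian domination.

Third, the remaining blocks might still carry a finite amount of stress. We exclude this using that $\log|z_i-z_j|$ is pluriharmonic. A computation of the type used in H\"ormander's $L^2$ estimates \cite{Hor} then shows that the stress is the Beurling transform of the density, up to a uniformly integrable term.

\subsection{Discussion}
For neutral data $\rho^+=\rho^-$, the interaction drops out of \eqref{MF}, whatever the value of $\bar\gamma$. The mean-field prediction is therefore the diffusivity $\frac12\sigma^2$. The true value is smaller, because each charge is surrounded by an excess of opposite charge. As $\gamma\uparrow\sigma^2$ the diffusivity in \eqref{heat} tends to $\frac14\sigma^2$, which is that of the midpoint of a bound pair. The range $\gamma<\sigma^2$ is the largest one in which (i) makes sense, since $Z_\rho=\infty$ otherwise.

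\subsection{Outlook}
We do not treat initial data far from local equilibrium, which have an initial layer. Neither do we treat data with a macroscopic charge density. Those evolve on a time scale which is $N$ times shorter, on which \cite{MPS} expects the Groma--Balogh equations.

\smallskip
Section \ref{s:prel} introduces the stress, the energy and the solution concept. Section \ref{s:gibbs} contains two estimates for local Gibbs measures. Theorems \ref{t:stress} and \ref{t:main} are stated and proved in Sections \ref{s:stress} and \ref{s:limit}.

\section{Preliminaries}\label{s:prel}

After a change of time, $\sigma=1$ and $\gamma=a\in(0,1)$. Throughout, $N$ is even and $\sum_ib^i=0$. We identify $\mathbb R^2$ with $\C$, write $\partial,\db$ for the complex derivatives, and set $z_{ij}:=z_i-z_j$. Let $\Omega\subset\C^N$ be the set of configurations of distinct points. We fix a radial probability density
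\begin{equation}\label{eta}
\eta=\int_{1/2}^1\frac{\one_{B(0,s)}}{\pi s^2}\,\omega(s)\,ds,\qquad \eta_\delta:=\delta^{-2}\eta(\cdot/\delta),
\end{equation}
where $\omega\in C_c^\infty(\frac12,1)$ is a probability density. Let
\[
\cW_\e(\bz):=\prod_{i<j}\big(|z_{ij}|^2+\e^2\big)^{ab^ib^j},\qquad \cW:=\cW_0 .
\]
The drift in \eqref{SDE} is $\frac12\nabla\log\cW$. The free energy and the Fisher information of a probability density $f$ on $\C^N$ are
\[
\cF(f):=\int f\log\frac f\cW,\qquad \cI(f):=\int_\Omega\Big|\nabla\log\frac f\cW\Big|^2f,
\]
with $\cI(f)=\infty$ unless $\sqrt{f/\cW}\in H^1_{\rm loc}(\Omega)$. We often use the entropy inequality $\E_fF\le H(f|P)+\log\E_Pe^F$.

Let $\cG$ be the set of probability densities
\[
\rho(z)=\exp\big(u(z)-|z|^2/(2s)\big),\qquad s>0,\quad u\in C_b^\infty(\C),
\]
where $C_b^\infty$ denotes the functions that are bounded together with all their derivatives. The heat flow preserves $\cG$: at each time, $e^u$ is a constant times a Gaussian average of a dilate of its initial value. The bounds on $s$, $1/s$ and $u$ are locally uniform in time.

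Write $x_k$ for the positive and $y_k$ for the negative particles. For all $\e\ge0$,
\begin{equation}\label{match}
\cW_\e(\bz)\le C_N\sum_{\varsigma}\prod_{k=1}^{N/2}|x_k-y_{\varsigma(k)}|^{-2a},
\end{equation}
where $\varsigma$ runs over all permutations. To see this (cf.\ \cite{LRV}), let $d(x,y):=(|x-y|^2+\e^2)^{1/2}$ and take a closest pair $(x,y)$ of opposite sign. For all other particles $x',y'$ we have $d(x,x')\le2d(y,x')$ and $d(y,y')\le2d(x,y')$. Remove the pair and use induction. By \eqref{match}, $Z_\rho<\infty$ for $\rho\in\cG$. Moreover, since $\sum_{i<j}b^ib^j=-N/2$, a change of variables gives
\begin{equation}\label{dil}
Z_{\lambda^2\rho(\lambda\,\cdot)}=Z_\rho\qquad(\lambda>0).
\end{equation}

\subsection{The stress}
For a smooth vector field $V:\C\to\C$ with bounded gradient, define
\begin{equation}\label{TY}
\cT[V]:=\sum_{i\ne j}b^ib^j\frac{V(z_i)-V(z_j)}{z_{ij}}+\sum_i\partial V(z_i),\qquad
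Y[V]:=D\sum_i\partial V(z_i)+\frac a2\cT[V].
\end{equation}
Both are bounded on $\Omega$, and $Y[V]=\cW^{-1}\sum_i\partial_i(V(z_i)\cW)$. The generator of \eqref{SDE} maps $\sum_i\psi(z_i)$ to
\begin{equation}\label{gen}
\Re Y[\nabla\psi]=\frac D2\sum_i\Delta\psi(z_i)+\frac a2\Re\cT[\nabla\psi].
\end{equation}
We call $\cT$ the \emph{shear stress}. By neutrality, $\cT[V]=0$ for $V(z)=z$.

The charge distribution and the (conjugate) electric field are
\[
q:=\sum_ib^i\delta_{z_i},\qquad \cC(\zeta):=\sum_i\frac{b^i}{\zeta-z_i}.
\]
Let $V$ be Lipschitz, smooth near the particles and vanishing at infinity, with $\db V$ of compact support. Then $V=\frac1{\pi z}*\db V$ and $\partial V=\cB\db V$, where $\cB$ is the Beurling transform, with kernel $-1/(\pi z^2)$. Inserting these formulas in \eqref{TY} gives, for any finite family of charges,
\begin{equation}\label{Tfield}
\cT[V]=-\frac1\pi\pv\!\int\db V\;\cC^2 .
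\end{equation}
We recall that $\cB$ is an isometry of $L^2$ and is of weak type $(1,1)$ \cite{AIM}.

The next lemma is a Ward identity; see \cite{AHM} for the one-component plasma in equilibrium.

\begin{lem}\label{l:ward}
Let $f$ have a finite second moment and $\cI(f)<\infty$. Put $w_i:=\partial_i\log(f/\cW)$, so that $\E_f\sum_i|w_i|^2=\frac14\cI(f)$. For $V$ as in \eqref{TY}, write $\partial_V:=\sum_iV(z_i)\partial_i$ and $V\cdot w:=\sum_iV(z_i)w_i$. If $G\in C^1(\Omega)$, and $G$ and $\partial_VG$ are bounded, then
\begin{equation}\label{ward}
\E_f\big[Y[V]\,G\big]=-\E_f\big[\partial_VG+G\;V\cdot w\big].
\end{equation}
\end{lem}
\begin{proof}
For $G$ with compact support in $\Omega$ this is integration by parts. In general, multiply $G$ by a cut-off at $|\bz|\sim1/\e$ and by cut-offs at $|z_{ij}|\sim\e$. Since $V$ is Lipschitz, $\partial_V$ of each cut-off is bounded uniformly in $\e$, and it tends to $0$ pointwise on $\Omega$. Conclude by dominated convergence.
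\end{proof}

\subsection{The energy}
Consider charges of total charge $Q$ at the centres of disjoint discs $B(z_i,r_i)\subset B(x,\ell)$. Spread each charge uniformly over the boundary of its disc, and spread the charge $-Q$ over $\partial B(x,\ell)$. The resulting field is
\[
\cC_*(\zeta)=\sum_ib^i\frac{\one_{|\zeta-z_i|>r_i}}{\zeta-z_i}-Q\frac{\one_{|\zeta-x|>\ell}}{\zeta-x}.
\]
Newton's theorem gives Onsager's identity \cite{Ons}
\begin{equation}\label{ons}
\frac1{2\pi}\int|\cC_*|^2=-2\sum_{i<j}b^ib^j\log|z_{ij}|-\sum_i\log r_i+Q^2\log\ell .
\end{equation}
For the full configuration $Q=0$, and we choose
\[
r_i:=\tfrac12\min\Big\{N^{-1/2},\min_{j\neq i}|z_{ij}|\Big\},\qquad B_i:=B(z_i,r_i),\qquad \ell_i:=\log\frac{N^{-1/2}}{r_i}\ge\log2 .
\]
We call the corresponding field $\cC_r$. It is holomorphic in each $B_i$. We define the energy in a set $A$, the total energy and the stress density by
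\[
\se(A):=\int_A|\cC_r|^2+\sum_{z_i\in A}\ell_i,\qquad \se:=\se(\C),\qquad \sT(\zeta):=\cC(\zeta)^2-\sum_i\frac{\one_{B_i}(\zeta)}{(\zeta-z_i)^2}.
\]
Note that $\se(A)$ controls the number of particles in $A$.

\begin{lem}\label{l:det}
There is a universal constant $C$ such that for all $\bz\in\Omega$:
\begin{enumerate}[label=(\roman*)]
\item $\int_A|\sT|\le C\se(A')$, where $A'$ is the $N^{-1/2}$-neighbourhood of $A$;
\item for smooth $V$ as in \eqref{Tfield}, $\big|\cT[V]+\frac1\pi\int\db V\,\sT\big|\le C\sum_ir_i\sup_{B_i}|\nabla\db V|$;
\item $|\cT[V]|\le C\|V\|_{C^2}\,\se$ for all $V\in C_b^\infty$;
\item $\int(1+|\xi|/\sqrt N)^{-1/2}|\hat\cC(\xi)|^2d\xi\le C\se$.
\end{enumerate}
\end{lem}
\begin{proof}
If $g$ is holomorphic in $B(z,r)$, then
\begin{equation}\label{hol}
\int_{B(z,r)}\frac{|g(\zeta)|}{|\zeta-z|}\,d\zeta\le C\|g\|_{L^2(B(z,r))},
\end{equation}
by the mean value property on $B(z,r/2)$ and Cauchy--Schwarz on the rest. Put $\cC_s:=\cC-\cC_r=\sum_ib^i\one_{B_i}/(\zeta-z_i)$. Then $\sT=\cC_r^2+2\cC_r\cC_s$, and (i) follows from \eqref{hol}. Part (ii) follows from \eqref{Tfield}, because $(\zeta-z_i)^{-2}$ has principal value zero on $B_i$. Part (iii) follows from (i) and (ii) after cutting off $V$ far away from all particles.

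For (iv), rescale space by $\sqrt N$. We have to bound $\|\cC_s\|^2_{H^{-1/4}}$ by $CN$. With $p=8/5$, the Sobolev embedding $H^{1/4}\subset L^{8/3}$ bounds it by $C\sum_\square\|\cC_s\|_{L^p(\square)}^2$, where the sum is over unit squares. If $m$ discs meet $\square$, then their radii satisfy $\sum r_i^2\le C$. By H\"older, $\|\cC_s\|^p_{L^p(\square)}\le C\sum r_i^{2-p}\le Cm^{p/2}$. Now sum over the squares.
\end{proof}

\subsection{Solutions}
Let $\bX^\e$ solve \eqref{SDE} with $K$ replaced by $K_\e(x):=x/(|x|^2+\e^2)$, and with initial law $f_0$.

\begin{defn}\label{d:sol}
A \emph{solution} of \eqref{SDE} with initial law $f_0$ is a limit point in law of $\bX^\e$ in $C([0,\infty);\C^N)$ as $\e\to0$, with $N$ fixed.
\end{defn}

For $a<\frac12$, the weak solution constructed in \cite[Theorem 4.1]{MPS} is a solution in this sense. It is obtained from the same regularization, with an additional cut-off that is inactive until two equal charges come within distance $1/\ell$, and it is shown there that this time tends to infinity with $\ell$. We do not need uniqueness, since our results hold for every solution.

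\begin{prop}\label{p:sol}
Let $H(f_0|P_\rho)<\infty$ for some $\rho\in\cG$. Then a solution exists. For every solution, $\bX_t$ has a density $f_t$ with finite second moment, and
\begin{equation}\label{diss}
\cF(f_t)+\frac12\int_0^t\cI(f_s)\,ds\le\cF(f_0).
\end{equation}
Let $\psi_t(z)$ be smooth, with $\nabla^2\psi$ bounded and $|\psi|+|\partial_t\psi|\le C(1+|z|^2)$ locally in time. Then $\Psi_t:=\sum_i\psi_t(z_i)$ satisfies
\begin{equation}\label{lin}
\E_{f_t}\Psi_t=\E_{f_0}\Psi_0+\int_0^t\E_{f_s}\big[\partial_s\Psi_s+\Re Y[\nabla\psi_s]\big]\,ds .
\end{equation}
\end{prop}
\begin{proof}
By \eqref{match} and the entropy inequality, $|\bz|^2$ and all $\log|z_{ij}|$ are $f_0$-integrable. The drift of $|\bX^\e|^2$ is bounded uniformly in $\e$. This gives compact containment of $\bX^\e$, and uniform integrability of $|\bX^\e_t|^2$.

Consider the functions $\varphi\in C_c^\infty(\C^N)$ with $\nabla_i\varphi=\nabla_j\varphi$ on $\{z_i=z_j\}$ for all $i\neq j$. They form an algebra. This algebra contains all sufficiently narrow radial bump functions around any point, so it is dense in $C_0(\C^N)$. For such $\varphi$, the drift and the diffusion coefficient of $\varphi(\bX^\e)$ are bounded uniformly in $\e$. Hence $\bX^\e$ is tight \cite[Theorem 3.9.1]{EK}.

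The drift $\frac12\nabla\log\cW_\e$ of $\bX^\e$ is smooth and bounded, so \eqref{diss} holds for $\bX^\e$ with $\cW_\e$ in place of $\cW$. As $\e\to0$, the right-hand side converges by dominated convergence. By \eqref{match}, $\cW_\e e^{-|\bz|^2}\to\cW e^{-|\bz|^2}$ in $L^1$. The free energy at time $t$ is thus lower semicontinuous along the sequence, by the joint lower semicontinuity of the relative entropy and the convergence of the second moments. In particular $\bX_t$ has a density. The Fisher information is lower semicontinuous by the formula
\[
\cI(f)=\sup_{\Xi\in C_c^\infty(\Omega)}\int\big(-2\operatorname{div}\Xi-2\,\Xi\cdot\nabla\log\cW-|\Xi|^2\big)f .
\]
Fatou's lemma gives \eqref{diss}. Finally, the generator of $\bX^\e$ applied to $\Psi_s$ is bounded and converges to \eqref{gen} locally uniformly on $\Omega$, which has full $f_s$-measure. This gives \eqref{lin}.
\end{proof}

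\section{Estimates for local Gibbs measures}\label{s:gibbs}

The first estimate is a form of the stability bound of Gunson and Panta \cite{GP}; see also \cite{LSZ}. It is where the condition $a<1$ enters uniformly in $N$.

\begin{lem}[Energy bound]\label{l:en}
For $\rho\in\cG$, every $N$ and every $f$,
\[
\E_f\Big[\se+\sum_i|z_i|^2\Big]\le C\big(H(f|P_\rho)+N\big).
\]
The constant depends only on $a$ and on bounds for $s$, $1/s$ and $\|u\|_\infty$.
\end{lem}
\begin{proof}
We first show that $Z_\rho\ge C^{-N}N^{aN/2}$. Place $N/2$ disjoint discs of radius $\frac12N^{-1/2}$ in $B(0,2)$. Restrict the integral to configurations with one particle of each sign in each disc. This set has volume $((N/2)!)^2(\pi/4N)^N\ge C^{-N}$. In the average of $\log\cW$ over this set, the interactions between different discs cancel, and each disc contributes at least $a\log N$. Jensen's inequality gives the bound.

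By \eqref{ons},
\[
\cW=N^{aN/2}\exp\Big(a\sum_i\ell_i-\frac a{2\pi}\int|\cC_r|^2\Big).
\]
Take $0<c\le a/(2\pi)$ so small that $a':=a+c<1$ and that $m:=\rho^De^{c|z|^2}$ is bounded and integrable. Then
\[
\E_{P_\rho}\exp\Big(c\,\se+c\sum_i|z_i|^2\Big)\le C^N\int e^{a'\sum_i\ell_i}\prod_im(z_i)\,d\bz .
\]
For an ordering of the particles, let $d_i$ be the distance from $z_i$ to the set of its predecessors. In half of all orderings the nearest neighbour of $z_i$ is a predecessor. So $\ell_i-\log2$ is at most the average over orderings of $2\log_+(1/(\sqrt Nd_i))$. By Jensen's inequality, $e^{a'\sum\ell_i}$ is at most $2^N$ times the average of $\prod_i\max\{1,(\sqrt Nd_i)^{-2a'}\}$. Integrate this product in reverse order. Each integration gives at most
\[
\|m\|_1+N\|m\|_\infty\int_{|z|<N^{-1/2}}(\sqrt N|z|)^{-2a'}dz\le C .
\]
The exponential moment is therefore at most $C^N$, and the entropy inequality finishes the proof.
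\end{proof}

The second estimate is Gaussian domination in the sense of \cite{FSS}. Here it comes from the symmetry between the two species.

\begin{lem}[Gaussian domination]\label{l:gd}
Let $\rho\in\cG$. If $\varphi$ is real, smooth and vanishes at infinity, and $\Delta\varphi$ has compact support, then
\begin{equation}\label{gd}
\E_{P_\rho}e^{q(\varphi)}\le\exp\Big(\frac1{8\pi a}\int|\nabla\varphi|^2\Big).
\end{equation}
Consequently, for every ball $A$, every $\ell>0$ and every $f$,
\begin{equation}\label{long}
\E_f\int_A|\cC*\eta_\ell|^2\le\frac{4\pi}a\Big(H(f|P_\rho)+C|A|\,\ell^{-2}\Big).
\end{equation}
\end{lem}
\begin{proof}
For measures $m,m'$ put $\langle m,m'\rangle:=-a\iint\log(|x-y|^2+\e^2)\,dm(x)\,dm'(y)$. This form is positive semidefinite on measures of mass zero. Hence $k(m,m'):=e^{\langle m,m'\rangle}$ is a positive definite kernel on measures of a given mass. For $\mathbf x\in\C^{N/2}$ let
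\[
m_{\mathbf x}:=\sum_k\delta_{x_k},\qquad dp(\mathbf x):=\prod_{k<l}|x_k-x_l|^{2a}\prod_k\rho(x_k)^D\,d\mathbf x .
\]
Then $Z^\e:=\iint k(m_{\mathbf x},m_{\mathbf y})\,dp\,dp\le Z_\rho$. The measure $\varsigma:=\Delta\varphi/(4\pi a)$ has mass zero. Apply the Cauchy--Schwarz inequality for $k$ to the law of $m_{\mathbf x}+\varsigma$ under $e^{-\langle\varsigma,m_{\mathbf x}\rangle}dp$ and the law of $m_{\mathbf y}$ under $dp$. This gives
\[
\iint e^{-\langle\varsigma,m_{\mathbf x}-m_{\mathbf y}\rangle}k(m_{\mathbf x},m_{\mathbf y})\,dp\,dp\le\big(Z^\e e^{\langle\varsigma,\varsigma\rangle}\big)^{1/2}(Z^\e)^{1/2}.
\]
As $\e\to0$ we have $-\langle\varsigma,q\rangle\to q(\varphi)$ and $\langle\varsigma,\varsigma\rangle\to\|\nabla\varphi\|_2^2/(4\pi a)$. Fatou's lemma yields \eqref{gd}.

Regard $L^2(A;\C)$ as a real Hilbert space, and let $\Pi v:=\eta_\ell*v\in L^2(\C)$ for $v$ in this space. Then $\|\Pi\|\le1$ and $\|\Pi\|_{\rm HS}^2\le C|A|\ell^{-2}$. We have $(v,\cC*\eta_\ell)=q(\varphi)$ with $\varphi=-\Re(\frac1z*\overline{\Pi v})$, and $\|\nabla\varphi\|_2\le2\pi\|\Pi v\|_2$. So \eqref{gd} gives
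\[
\E_{P_\rho}\exp(v,\cC*\eta_\ell)\le\exp\Big(\frac\pi{2a}\|\Pi v\|_2^2\Big).
\]
Take for $v$ a standard Gaussian vector in a finite-dimensional subspace, multiplied by $(a/2\pi)^{1/2}$, and average over $v$. Use that $\E e^{\theta g^2}\le e^{2\theta}$ for a standard normal $g$ and $0\le\theta\le\frac14$. Letting the subspace increase, we obtain
\[
\E_{P_\rho}\exp\Big(\frac a{4\pi}\int_A|\cC*\eta_\ell|^2\Big)\le\exp\Big(\frac12\|\Pi\|^2_{\rm HS}\Big).
\]
The entropy inequality gives \eqref{long}.
\end{proof}

\section{The shear stress vanishes}\label{s:stress}

\begin{thm}[Bound on the shear stress]\label{t:stress}
Let $0<a<1$, $\rho\in\cG$ and $V\in C_b^\infty(\C;\C)$. For infinitely many even $N$, let $f_N$ be probability densities with
\[
H(f_N|P_\rho)+\cI(f_N)\le C_1N .
\]
Put $\sh:=\limsup_N\frac1NH(f_N|P_\rho)$. Then, with a constant $C_0$ that depends only on $a$,
\[
\limsup_{N\to\infty}\frac1N\big|\E_{f_N}\cT[V]\big|\le C_0\|V\|_{C^1}\,\sh .
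\]
\end{thm}

It is essential that the bound is linear in $\sh$, as this is what Gronwall's lemma requires.

In this section $\E=\E_{f_N}$, and $\sB$ is a fixed ball around $0$. Constants $C$ may depend on $a,\rho,C_1,V$ and $\sB$, but not on $N$ or on the parameters introduced below. The symbol $C_0$ denotes constants that depend only on $a$. By Lemma \ref{l:en},
\begin{equation}\label{apriori}
\E\,\se+\E\sum_i|z_i|^2\le CN .
\end{equation}
We work with blocks of radius $\delta:=R/\sqrt N$, where $R\ge1$. The \emph{block stress} at $x\in\C$ is
\[
\tau_R(x):=\frac1N\cT[V_x],\qquad V_x:=\frac1{\pi z}*\eta_\delta(\cdot-x).
\]
Since $\db V_x=\eta_\delta(\cdot-x)$, Lemma \ref{l:det}(ii) gives
\begin{equation}\label{tauT}
\int\Big|\tau_R+\frac1{\pi N}\,\sT*\eta_\delta\Big|\,dx\le\frac CR .
\end{equation}
Theorem \ref{t:stress} follows from the next two propositions.

\begin{prop}[One-block estimate]\label{p:one}
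For all $\Lambda\geq1$ and $\theta>0$ there is a bounded sequence $R_N\ge1$ such that
\[
\limsup_{N\to\infty}\E\int_\sB\min\{|\tau_{R_N}|,\Lambda\}\,dx\le C_0\sh+\theta .
\]
\end{prop}

\begin{prop}[Concentrations cancel]\label{p:conc}
For all $V\in C_c^\infty(\sB)$ and $\theta>0$ there is $\Lambda\ge1$ such that, for all $N$ and all $1\le R\le\sqrt N$,
\[
\Big|\E\int\db V\,\tau_R\,dx\Big|\le\|\db V\|_\infty\,\E\int_\sB\min\{|\tau_R|,\Lambda\}\,dx+\theta .
\]
\end{prop}

\subsection{Slip along an ellipse}
For $\mu\in\C$ let $A_\mu z:=z+\mu\bar z$. Fix $x\in\C$, $s\in[\frac12,1]$ and $|\mu|\le\frac1{20}$, and consider the ellipse
\[
U:=x+A_\mu B(0,s\delta).
\]
Let $\bz\in\Omega$ have no particle on $\partial U$, and let $I$ be the set of indices of the particles in $U$. The configuration $\Phi_\alpha\bz$ is obtained by the replacement
\[
z_i\mapsto x+A_\mu e^{i\alpha}A_\mu^{-1}(z_i-x)\qquad(i\in I),
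\]
with the other particles unchanged. The flow $\Phi_\alpha$ preserves the set $I$ and the Lebesgue measure. We expand the field on $\partial U$ as
\[
\cC\big(x+A_\mu(s\delta e^{i\vartheta})\big)=\sum_{k\in\mathbb Z}c_ke^{ik\vartheta},
\]
put $r_i':=\min\{r_i,\operatorname{dist}(z_i,\partial U)\}$ for all $i$, and define
\[
\sS^2:=\delta^2\sum_{k\ne0}\frac{|c_k|^2}{|k|},\qquad \sA:=\sum_{i=1}^N\log\frac{r_i}{r_i'},\qquad \sX:=\se(B(x,3\delta))+\sA+\delta^2|c_0|^2+\sS^2 .
\]

\begin{lem}\label{l:slip}
With universal implied constants, $\log\big(\cW(\Phi_\alpha\bz)/\cW(\bz)\big)=O(\sX)$ for all $\alpha$, and
\[
\log\frac{\cW(\Phi_{\pi/2}\bz)}{\cW(\bz)}=\frac{2a}\pi\Re\Big[\mu\Big(\int_U\sT-c_0^2|U|\Big)\Big]+O\big(|\mu|^2\sX+\sS\sqrt\sX+\sA\big).
\]
\end{lem}
\begin{proof}
We may take $x=0$.

\smallskip\noindent\textbf{Step 1:} The field of the interior particles. Let $\cC_I$ be this field, and let
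\[
h(\zeta):=\frac1{2\pi i}\oint_{\partial U}\frac{\cC(\zeta')-c_0}{\zeta'-\zeta}\,d\zeta' .
\]
By the residue theorem,
\begin{equation}\label{CI}
\cC_I=(\cC-c_0)\one_U-h .
\end{equation}
The Cauchy transform maps $L^2(B(0,4\delta))$ to $H^1(B(0,4\delta))$, and $H^1$ functions have traces in $H^{1/2}(\partial U)$. By duality and scaling,
\[
\|h\|_{L^2(B(0,4\delta))}\le C\sS .
\]
Let $Q:=\sum_Ib^i$ and $p:=\sum_Ib^iz_i$. These are the first two Laurent coefficients of $\cC_I=-h$ outside $B(0,2\delta)$. Laurent modes are orthogonal on annuli, so
\begin{equation}\label{tail}
Q^2+\delta^{-2}|p|^2+\int_{|\zeta|>2\delta}|\cC_I-Q/\zeta|^2\le C\sS^2 .
\end{equation}
Let $\cC_*$ be the field in \eqref{ons} for the particles in $I$, with radii $r_i'$ and $\ell=2\delta$. Changing the radii from $r_i$ to $r_i'$ changes $\cC_r$ by a function of squared $L^2$ norm $2\pi\sA$. Hence \eqref{CI} and \eqref{tail} give
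\[
\|\cC_*\|_2^2+|I|\le C\sX .
\]

\noindent\textbf{Step 2:} The interior energy. For $|\nu|<1$ consider the holomorphic function
\[
F(\nu):=\sum_{i<j,\ i,j\in I}b^ib^j\log\Big(1+\nu\frac{\bar z_{ij}}{z_{ij}}\Big).
\]
Its real part is the change of $\sum b^ib^j\log|z_{ij}|$ under $A_\nu$. For $|\nu|\le\frac12$, the discs $B(A_\nu z_i,r_i'/2)$, $i\in I$, are disjoint and lie in $B(0,2\delta)$. Apply \eqref{ons} to these discs, whose left-hand side is nonnegative, and compare with \eqref{ons} for $\cC_*$. This gives
\[
2\Re F(\nu)\le\frac1{2\pi}\|\cC_*\|_2^2+|I|\log2\le C\sX .
\]
Since $F(0)=0$, the Borel--Carath\'eodory inequality yields
\[
|F'(0)|\le C\sX,\qquad|F(\nu)-\nu F'(0)|\le C|\nu|^2\sX\quad\text{for }|\nu|\le\tfrac14 .
\]
A computation shows that
\[
A_\mu e^{i\alpha}A_\mu^{-1}z=\frac{(e^{i\alpha}-|\mu|^2e^{-i\alpha})z-2i\mu\sin\alpha\;\bar z}{1-|\mu|^2}=:\lambda_\alpha(z+\nu_\alpha\bar z).
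\]
Here $\log|\lambda_\alpha|=O(|\mu|^2)$, $|\nu_\alpha|\le\frac14$ and $\nu_{\pi/2}=-2\mu+O(|\mu|^3)$. Under $\Phi_\alpha$, the sum of $b^ib^j\log|z_{ij}|$ over the pairs in $I$ therefore changes by
\begin{equation}\label{inner}
\Re F(\nu_\alpha)+\tfrac12(Q^2-|I|)\log|\lambda_\alpha|=\Re\big(\nu_\alpha F'(0)\big)+O(|\mu|^2\sX).
\end{equation}

\noindent\textbf{Step 3:} The interaction with the exterior. This equals $\sum_Ib^iv(z_i)$, where $v:=\sum_{j\notin I}b^j\log|\cdot-z_j|$. In $U$ we have $2\partial v=\cC-\cC_I=c_0+h$. So
\[
v=\text{const}+\Re(c_0\zeta)+v_1,
\]
where $v_1$ is harmonic in $U$, has mean zero, and satisfies $|\nabla v_1|=|h|$. The constant contributes the same amount before and after the move. The linear part contributes $O(|c_0||p|)=O(\sS\sqrt\sX)$, both before and after.

Extend $v_1$ to a function in $H^1_0(B(0,2\delta))$ with $\|\nabla v_1\|_2\le C\sS$. By the mean value property, $\sum_Ib^iv_1(z_i)$ is the integral of $v_1$ against the spread-out charges. It is thus at most $C\|\nabla v_1\|_2\|\cC_*\|_2\le C\sS\sqrt\sX$ in absolute value. The same argument applies to the moved particles with radii $r_i'/2$. Indeed, these discs are disjoint and lie in $U$, and by \eqref{ons} and \eqref{inner} their field has squared norm at most $C\sX$.

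So the interaction with the exterior changes by $O(\sS\sqrt\sX)$. Together with \eqref{inner} this proves the first claim. It also gives
\begin{equation}\label{almost}
\log\frac{\cW(\Phi_{\pi/2}\bz)}{\cW(\bz)}=-4a\Re\big(\mu F'(0)\big)+O\big(|\mu|^2\sX+\sS\sqrt\sX\big).
\end{equation}

\noindent\textbf{Step 4:} Identification of $F'(0)$. Apply \eqref{Tfield} to the particles in $I$, with $V=\bar z$ in $B(0,2\delta)$ and $V=4\delta^2/z$ outside. With \eqref{CI} we get
\[
-2\pi F'(0)=\pv\!\int_{B(0,2\delta)}\cC_I^2=\pv\!\int_U\cC_I^2+O(\sS^2).
\]
In $U$ we have $\cC=\cC_I+c_0+h$. By \eqref{hol} on the discs $B(z_i,r_i')$, we have $\int_Uh\,\cC_I=O(\sS\sqrt\sX)$. Moreover,
\[
\int_U\cC_I=\int_{B(0,2\delta)}\cC_I+O(\delta\sS)=-\pi\bar p+O(\delta\sS)=O(\delta\sS).
\]
Expanding the square, we obtain
\[
\pv\!\int_U\cC^2=-2\pi F'(0)+c_0^2|U|+O(\sS\sqrt\sX).
\]
Finally, each disc $B(z_i,r_i')$ lies either inside or outside $U$, so $\pv\int_U\cC^2=\int_U\sT+O(\sA)$. Insert this in \eqref{almost}.
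\end{proof}

\subsection{The one-block estimate}

\begin{proof}[Proof of Proposition \ref{p:one}]
We use parameters $\mu_0\in(0,\frac1{20}]$ and $\Gamma,M,J\ge1$, which are fixed in Step 4. The parameter $\mu$ takes the four values $\pm\mu_0,\pm i\mu_0$. The quantities $c_k,\sS,\sA,\sX$ are now functions of $(\bz,x,s,\mu)$. All estimates are uniform in $s$ and $\mu$.

\smallskip\noindent\textbf{Step 1:} Choice of the scale. As a function of $x$, the coefficient $c_k$ is obtained from $\cC$ by a Fourier multiplier of modulus $|J_k(s\delta|A_\mu^\top\xi|)|$, where $J_k$ is the Bessel function. We recall that
\[
\sum_kJ_k(y)^2=1,\qquad 1-J_0(y)^2\le y^2,\qquad |J_k(y)|\le y^{-1/3};
\]
see \cite{Lan} for the last bound. Splitting the sum at $|k|=y$ when $y\geq1$, we get
\[
\sum_{k\ne0}\frac{J_k(y)^2}{|k|}\le C\,\mathsf w(y),\qquad \mathsf w(y):=\min\{y^2,y^{-1/2}\}.
\]
Write $\xi':=|\xi|/\sqrt N$. By Plancherel,
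\[
\int\frac{\sS^2}{R^2}\,dx\le\frac CN\int\mathsf w(R\xi')|\hat\cC|^2d\xi .
\]
The sum of $\mathsf w(R\xi')$ over $R\in\{M,2M,\dots,2^JM\}$ is at most $C(1+\xi')^{-1/2}$. By Lemma \ref{l:det}(iv) and \eqref{apriori}, one of these values $R=R_N$ satisfies
\begin{equation}\label{Ssmall}
\E\int\frac{\sS^2}{R^2}\,dx\le\frac CJ .
\end{equation}
We fix this $R$. In the same way $\E\int|c_0|^2dx\le CN$. Each particle contributes at most $C\delta r_i$ to $\int\sA\,dx$. With $\Theta:=\se(B(x,3\delta))/R^2$ we conclude that
\begin{equation}\label{Xbound}
\int\frac{\sA}{R^2}\,dx\le\frac CM,\qquad \E\int\Theta\,dx+\E\int\frac{\sX}{R^2}\,dx\le C .
\end{equation}
Next, put $\ell:=\sqrt{M/N}$ and split $\cC=\cC*\eta_\ell+(\cC-\cC*\eta_\ell)$ in the definition of $c_0$. For the second part, the squared multiplier is at most
\[
C(M\xi')^{-1/2}\min\{1,\sqrt M\xi'\}^{1/2}\le CM^{-1/4}(1+\xi')^{-1/2}.
\]
For the first part we use Jensen's inequality and \eqref{long} on the ball $2\sB$. For large $N$ this gives
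\begin{equation}\label{c0}
\frac1N\E\int_\sB|c_0|^2dx\le\frac{8\pi}a\,\frac{H(f_N|P_\rho)}N+CM^{-1/4}.
\end{equation}

\noindent\textbf{Step 2:} A slip rarely lowers the energy. For fixed $(x,s,\mu)$ define the events
\[
\cE_1:=\{\sX>\Gamma^2R^2\},\qquad \cE_2:=\{\sX\le\Gamma^2R^2,\ \cW(\Phi_{\pi/2}\bz)>e^R\,\cW(\bz)\}.
\]
The function $g:=\sqrt{f_N/\cW}$ is absolutely continuous along almost every orbit of $\Phi_\alpha$, and each particle moves with speed at most $C\delta$. Hence
\[
g(\bz)^2\le2g(\Phi_{\pi/2}\bz)^2+C|I|\,\delta^2\int_0^{\pi/2}\sum_{i\in I}|\nabla_ig|^2(\Phi_\alpha\bz)\,d\alpha .
\]
Multiply by $\cW(\bz)$ and integrate over $\cE_2$. On $\cE_2$ we have $|I|\le C\Gamma^2R^2$, and $\cW(\bz)\le e^{C\Gamma^2R^2}\cW(\Phi_\alpha\bz)$ by Lemma \ref{l:slip}. Since $\Phi_\alpha$ preserves Lebesgue measure,
\[
\P(\cE_2)\le2e^{-R}+C_{\Gamma,R}\,\delta^2\,\E\sum_{z_i\in U}|w_i|^2 .
\]
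The integral of the last term over $x$ is at most $C_{\Gamma,R}\,\delta^4\cI(f_N)=O(1/N)$. With \eqref{Xbound} and Markov's inequality, we find
\begin{equation}\label{bad}
\int_\sB\P(\cE_1\cup\cE_2)\,dx\le C\big(\Gamma^{-2}+e^{-M}\big)+o(1)\qquad\text{as }N\to\infty .
\end{equation}

\noindent\textbf{Step 3:} The stress in a block. Note that $N|U|$ is comparable to $R^2$, and that $\sS\sqrt\sX\le\mu_0^2\sX+\mu_0^{-2}\sS^2$. Outside $\cE_1\cup\cE_2$ we apply Lemma \ref{l:slip}, and on $\cE_1\cup\cE_2$ we apply Lemma \ref{l:det}(i). This gives
\[
\Re\Big[\frac\mu{\mu_0}\,\frac1{N|U|}\int_U\sT\Big]\le\frac{|c_0|^2}N+\frac C{R^2}\Big(\mu_0\sX+\frac{\sS^2}{\mu_0^3}+\frac{\sA+R}{\mu_0}\Big)+C\Theta\,\one_{\cE_1\cup\cE_2}=:\Upsilon .
\]
Integrate against $\omega(s)\,ds$. By \eqref{eta},
\[
\int\frac{\one_U}{|U|}\,\omega(s)\,ds=\frac{\eta_\delta(A_\mu^{-1}(\cdot-x))}{1-\mu_0^2}.
\]
This differs from $\eta_\delta(\cdot-x)$ by at most $C\mu_0\delta^{-2}\one_{B(x,2\delta)}$. Using Lemma \ref{l:det}(i) again, and all four values of $\mu$, we obtain
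\[
\frac1N|\sT*\eta_\delta|(x)\le C\mu_0\Theta+\sqrt2\sum_\mu\int\Upsilon\,\omega(s)\,ds .
\]

\noindent\textbf{Step 4:} Conclusion. Where $\Theta>\Gamma$ we bound $\min\{|\tau_R|,\Lambda\}$ by $\Lambda$. By \eqref{Xbound} this contributes at most $C\Lambda/\Gamma$. Where $\Theta\le\Gamma$ we use Step 3, together with \eqref{tauT} and \eqref{Ssmall}--\eqref{bad}. The result is
\[
\limsup_{N\to\infty}\E\int_\sB\min\{|\tau_R|,\Lambda\}\,dx\le C_0\sh+C\Big(\mu_0+\frac\Lambda\Gamma+\frac1{\mu_0^3J}+\frac1{\mu_0M}+M^{-1/4}+\Gamma e^{-M}\Big).
\]
Choose first $\mu_0$ small and $\Gamma$ large, and then $J$ and $M$ large.
\end{proof}

\subsection{Concentrations of the stress}

\begin{proof}[Proof of Proposition \ref{p:conc}]
Let $n(x):=\frac1N\sum_i\eta_\delta(x-z_i)$ be the block density, and let $y(x):=\frac2{aN}Y[V_x]$. Since $\partial V_x=(\cB\eta_\delta)(\cdot-x)$, definition \eqref{TY} reads
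\begin{equation}\label{balance}
\tau_R=y-\frac{2D}a\,\cB n .
\end{equation}

\noindent\textbf{Step 1:} We show that
\begin{equation}\label{y}
\E\int_\sB|y|^{3/2}dx\le C .
\end{equation}
Fix $x$, and put $Y:=Y[V_x]$ and $\tilde V:=\overline{V_x}\,\db V_x$. The denominators $z_{ij}$ in \eqref{TY} are holomorphic. Hence, when we apply $\sum_i\overline{V_x(z_i)}\,\db_i$ to $Y$, only the field $V_x$ is differentiated. Taking the complex conjugate of the result, we find the Bochner-type identity
\begin{equation}\label{boch}
\partial_{V_x}\overline Y=\overline{Y[\tilde V]}-\sum_i|\db V_x(z_i)|^2 .
\end{equation}
Let
\[
\sd_i:=(\delta^2+|z_i-x|^2)^{1/2},\qquad \sM:=1+\frac1N\sum_i\sd_i^{-1/2}.
\]
We have $|V_x(z_i)|\le C/\sd_i$, $|\db V_x|\le C\delta^{-2}$ and $\delta^{-2}\le N$. These bounds and Cauchy--Schwarz give
\begin{gather*}
|\partial_{V_x}\sM^{-1}|\le CN\sM^{-1},\qquad |\partial_{\tilde V}\sM^{-1}|\le CN^2,\qquad \sum_i|\db V_x(z_i)|^2\le CN^2n(x),\\
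|V_x\cdot w|^2\le CN\sM\sum_i\sd_i^{-3/2}|w_i|^2,\qquad |\tilde V\cdot w|\le C\sqrt N\sum_i\eta_\delta(z_i-x)|w_i| .
\end{gather*}
Apply \eqref{ward} to $V_x$ with $G=\overline Y/\sM$, which is admissible by \eqref{boch}. We get
\[
\E\frac{|Y|^2}\sM\le CN^2\,\E n(x)+\Big|\E\frac{Y[\tilde V]}\sM\Big|+\E\frac{|Y|\,(CN+|V_x\cdot w|)}\sM .
\]
For the second term we apply \eqref{ward} to $\tilde V$ with $G=1/\sM$. For the third we use Young's inequality. Dividing by $N^2$ gives
\[
\E\frac{|y(x)|^2}{\sM}\le C\,\E\Big[1+n(x)+N^{-3/2}\sum_i\eta_\delta(z_i-x)|w_i|+\frac1N\sum_i\sd_i^{-3/2}|w_i|^2\Big].
\]
The integral of the right-hand side over $\sB$ is at most $C(1+\cI(f_N)/N)\le C$. Also $\int_\sB\sM^3dx\le C$ for every configuration. H\"older's inequality now gives \eqref{y}.

\smallskip\noindent\textbf{Step 2:} The tail of the density. Let $\tilde n:=\frac1N\sum_i\one_{B_i}/|B_i|$. The discs are disjoint, so $\int\tilde n\log(e+\tilde n)\le C\se/N$. Moreover, $n(x)$ is at most $C$ times the average of $\tilde n$ over $B(x,2\delta)$. By Jensen's inequality and \eqref{apriori}, $\E\int n\log(e+n)\le C$. Thus $\epsilon(\lambda):=\E\int(n-\lambda)_+dx$ satisfies
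\[
\int_1^\infty\epsilon(\lambda)\frac{d\lambda}\lambda\le C .
\]
Since $\int^\infty\frac{d\lambda}{\lambda\log\lambda}=\infty$, for every $\lambda_0\ge e$ there is $\lambda_1$, independent of $N$ and $R$, such that
\begin{equation}\label{level}
\epsilon(\lambda)\log\lambda\le1/\lambda_0\qquad\text{for some }\lambda\in[\lambda_0,\lambda_1].
\end{equation}

\noindent\textbf{Step 3:} Conclusion. Take $\lambda$ as in \eqref{level}. By \eqref{balance}, $\tau_R=\tau'+\tau''$ with
\[
\tau':=y-\frac{2D}a\cB\min\{n,\lambda\},\qquad \tau'':=-\frac{2D}a\cB(n-\lambda)_+ .
\]
Since $\cB\db V=\partial V$ is bounded, we have $|\E\int\db V\,\tau''|\le C\epsilon(\lambda)$. The weak type $(1,1)$ bound gives
\[
\E\int_\sB\min\{|\tau''|,\lambda^2\}\le\frac{|\sB|}\lambda+\int_{1/\lambda}^{\lambda^2}\frac{C\epsilon(\lambda)}s\,ds\le\frac C{\lambda_0}.
\]
Next, $\|\cB\min\{n,\lambda\}\|_2^2\le\lambda$. With \eqref{y} this implies $\E\int_\sB|\tau'|^{3/2}\le C\lambda^{3/4}$, and hence $\E\int_\sB(|\tau'|-\lambda^2)_+\le C\lambda^{-1/4}$. Finally,
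\[
|\tau'|\le(|\tau'|-\lambda^2)_++\min\{|\tau_R|,\lambda^2\}+\min\{|\tau''|,\lambda^2\}.
\]
The claim follows with $\Lambda=\lambda_1^2$, once $\lambda_0$ is so large that $C\lambda_0^{-1/4}\le\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stress}]
First let $V\in C_c^\infty(\sB)$. Given $\theta$, take $\Lambda$ from Proposition \ref{p:conc} and then $R_N$ from Proposition \ref{p:one}. By linearity,
\[
\int\db V\,\tau_{R_N}\,dx=\frac1N\cT[V*\eta_\delta].
\]
By Lemma \ref{l:det}(iii) and \eqref{apriori}, the expectation of this differs from $\frac1N\E\cT[V]$ by $O(\delta)$, which tends to $0$. Letting $\theta\to0$ proves the theorem for such $V$.

For general $V$, let $\chi\in C_c^\infty$ equal $1$ on $B(0,1)$, and for $L\geq1$ write $V=\chi(\cdot/L)V+V'$. The first part is covered by the previous case, with a bound independent of $L$. By \eqref{TY} and by \eqref{ward} with $G=1$,
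\[
\frac a2\E\cT[V']=-\E[V'\cdot w]-D\,\E\sum_i\partial V'(z_i).
\]
By \eqref{apriori}, the expected number of particles outside $B(0,L)$ is at most $CN/L^2$, where $C$ does not depend on $L$. Cauchy--Schwarz gives $|\E\cT[V']|\le CN/L$. Now let $L\to\infty$.
\end{proof}

\section{The limit as $N\to\infty$}\label{s:limit}

We state the main theorem in the original parameters. The empirical measures of the two species are
\[
L^{N,\pm}_t:=\frac1N\sum_{i:\,b^i=\pm1}\delta_{X^i_t}.
\]

\begin{thm}[Hydrodynamic limit]\label{t:main}
Let $0<\gamma<\sigma^2$ and $\rho_0\in\cG$, and let $\rho_t$ be the solution of \eqref{heat} with initial datum $\rho_0$. For each even $N$, let $\sum_ib^i=0$, and let $\bX^N$ be any solution of \eqref{SDE} in the sense of Definition \ref{d:sol}. Denote the law of $\bX_t^N$ by $f^N_t$, and assume that
\[
H(f^N_0|P_{\rho_0})=o(N).
\]
Then for every $t\ge0$:
\begin{enumerate}[label=(\roman*)]
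\item $H(f_t^N|P_{\rho_t})=o(N)$;
\item $L^{N,+}_t$ and $L_t^{N,-}$ converge narrowly to $\frac12\rho_t$, in probability.
\end{enumerate}
\end{thm}

We return to $\sigma=1$, so that \eqref{heat} reads $\partial_t\rho=\frac D2\Delta\rho$. We first apply Theorem \ref{t:stress} to the local Gibbs measures themselves.

\begin{lem}\label{l:Z}
For all $\rho,\rho'\in\cG$ we have $\log(Z_{\rho'}/Z_\rho)=o(N)$. For all real $\varphi\in C_b^\infty$ and $\theta>0$ there is $c>0$ such that, for large $N$,
\begin{equation}\label{ld}
P_\rho\Big(\Big|\frac1N\sum_i\varphi(z_i)-\int\varphi\rho\Big|>\theta\Big)\le e^{-cN}.
\end{equation}
\end{lem}
\begin{proof}
For $f=P_\rho$ we have $w_i=D\,\partial\log\rho(z_i)$, so $\cI(P_\rho)\le CN$ by Lemma \ref{l:en}. Theorem \ref{t:stress} applies with $\sh=0$. By Lemma \ref{l:en}, the mean empirical measures $\E_{P_\rho}\frac1N\sum_i\delta_{z_i}$ are tight. Let $m$ be a limit point. From \eqref{ward} with $G=1$ we get
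\[
\int(\partial V+V\partial\log\rho)\,dm=0\qquad\text{for all }V\in C_c^\infty .
\]
So the real distribution $m/\rho$ satisfies $\partial(m/\rho)=0$. It is therefore constant, and $m=\rho$.

By \eqref{dil} we may assume that $\rho$ and $\rho'$ have the same Gaussian factor. Then $\rho^{(\lambda)}:=(1-\lambda)\rho+\lambda\rho'$ lies in $\cG$ for $\lambda\in[0,1]$, and $\partial_\lambda\log\rho^{(\lambda)}$ is bounded. By the first part,
\[
\frac1N\frac d{d\lambda}\log Z_{\rho^{(\lambda)}}=D\,\E_{P_{\rho^{(\lambda)}}}\frac1N\sum_i\partial_\lambda\log\rho^{(\lambda)}(z_i)\longrightarrow D\int\partial_\lambda\rho^{(\lambda)}=0 .
\]
Dominated convergence proves the first claim. Applying it with $\rho'$ proportional to $\rho e^{\lambda\varphi}$, we find for all $\lambda\in\mathbb R$ that
\[
\frac1N\log\E_{P_\rho}e^{D\lambda\sum_i\varphi(z_i)}\longrightarrow D\log\int\rho\,e^{\lambda\varphi}.
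\]
The exponential Chebyshev inequality with small $|\lambda|$ gives \eqref{ld}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $T>0$. For $t\le T$ write $\rho_t=\exp(u_t-|z|^2/(2s_t))$, and put
\[
\psi_t:=D\log\rho_t,\qquad \Psi_t:=\sum_i\psi_t(z_i),\qquad H_N(t):=H(f^N_t|P_{\rho_t}).
\]
Then
\begin{equation}\label{HF}
H_N(t)=\cF(f^N_t)-\E_{f^N_t}\Psi_t+\log Z_{\rho_t}.
\end{equation}

\noindent\textbf{Step 1:} A priori bounds. By \eqref{lin} with $\psi=|z|^2$ and by Lemma \ref{l:en},
\[
\E\sum_i|X_t^i|^2=\E\sum_i|X_0^i|^2+2DNt\le CN .
\]
Hence $|\E\Psi_t|\le CN$. By \eqref{dil} and the boundedness of $u_t$, we also have $|\log(Z_{\rho_t}/Z_{\rho_0})|\le CN$. Now \eqref{diss}, \eqref{HF} and $H_N\ge0$ give
\begin{equation}\label{bounds}
\sup_{t\le T}H_N(t)+\int_0^T\cI(f^N_t)\,dt\le CN .
\end{equation}
By Lemmas \ref{l:det}(iii) and \ref{l:en}, it follows that
\begin{equation}\label{crude}
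\sup_{t\le T}\big|\E_{f^N_t}\cT[\nabla u_t]\big|\le CN .
\end{equation}

\noindent\textbf{Step 2:} The relative entropy inequality. By \eqref{diss}, \eqref{lin} and \eqref{HF},
\[
H_N(t)\le H_N(0)+\log\frac{Z_{\rho_t}}{Z_{\rho_0}}-\int_0^t\Big(\frac12\cI(f_s^N)+\E\,\partial_s\Psi_s+\Re\E\,Y[\nabla\psi_s]\Big)ds .
\]
For almost every $s$ we have $\cI(f^N_s)<\infty$. Then \eqref{ward} with $G=1$ gives
\[
-2\Re\E\,Y[\nabla\psi_s]=\E\Big[\nabla\Psi_s\cdot\nabla\log\frac{f_s^N}\cW\Big]\le\frac12\cI(f^N_s)+\frac12\E|\nabla\Psi_s|^2 .
\]
Therefore
\[
-\frac12\cI(f_s^N)-\E\,\partial_s\Psi_s-\Re\E\,Y[\nabla\psi_s]\le\E\Big[\Re Y[\nabla\psi_s]+\frac12|\nabla\Psi_s|^2-\partial_s\Psi_s\Big].
\]
The heat equation for $\rho$ is equivalent to $\partial_s\psi=\frac D2\Delta\psi+\frac12|\nabla\psi|^2$. By \eqref{gen}, all terms in the last bracket cancel except for the shear stress. Since $\cT$ vanishes on $V(z)=z$, we arrive at
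\begin{equation}\label{rel}
H_N(t)\le H_N(0)+\log\frac{Z_{\rho_t}}{Z_{\rho_0}}+\frac{aD}2\int_0^t\Re\E_{f^N_s}\cT[\nabla u_s]\,ds .
\end{equation}

\noindent\textbf{Step 3:} Proof of (i). Let $\sh(t):=\limsup_NH_N(t)/N$, which is bounded by \eqref{bounds}. Let $\Lambda>0$. The set of times $s\le T$ with $\cI(f^N_s)>\Lambda N$ has measure at most $C/\Lambda$. By \eqref{crude}, it contributes at most $CN/\Lambda$ to \eqref{rel}. For each fixed $s$, Theorem \ref{t:stress} applied along those $N$ with $\cI(f_s^N)\le\Lambda N$ gives
\[
\limsup_{N\to\infty}\frac1N\big|\E_{f^N_s}\cT[\nabla u_s]\big|\,\one_{\{\cI(f^N_s)\le\Lambda N\}}\le C\sh(s),
\]
where $C$ does not depend on $\Lambda$ or $s$. Divide \eqref{rel} by $N$, and use Lemma \ref{l:Z} and the reverse Fatou lemma. This gives
\[
\sh(t)\le C\int_0^t\sh(s)\,ds+\frac C\Lambda .
\]
Letting $\Lambda\to\infty$ and applying Gronwall's lemma, we obtain $\sh=0$.

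\smallskip\noindent\textbf{Step 4:} Proof of (ii). Let $\varphi\in C_c^\infty$ be real. Apply the entropy inequality to $cN$ times the indicator of the event in \eqref{ld}, with $\rho=\rho_t$. It shows that this event has $f^N_t$-probability at most $(H_N(t)+\log2)/(cN)$, which tends to $0$. So
\[
\int\varphi\,d(L_t^{N,+}+L_t^{N,-})\longrightarrow\int\varphi\rho_t\qquad\text{in probability}.
\]
By \eqref{gd} and the entropy inequality, $\lambda\,\E|q(\varphi)|\le H_N(t)+\log2+C\lambda^2$ for all $\lambda>0$. Hence $\E|q(\varphi)|=o(\sqrt N)$, and so $\int\varphi\,d(L_t^{N,+}-L_t^{N,-})\to0$ in probability. Both $L_t^{N,\pm}$ and $\frac12\rho_t$ have mass $\frac12$, so the convergence extends to all bounded continuous $\varphi$.
\end{proof}

\begin{rem}
If $\rho_0$ is Gaussian and $f_0^N=P_{\rho_0}$, then $\nabla u_s=0$. In this case \eqref{rel} and \eqref{dil} give $f^N_t=P_{\rho_t}$ exactly, for every $N$. For other profiles the shear stress does not vanish at finite $N$, and Theorem \ref{t:stress} is needed.
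\end{rem}

\end{document}
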